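\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathrsfs,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\dd}{\mathtt{d}}
\newcommand{\HH}{\mathbb{H}^{\dd}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Closed geodesics in non-amenable covers]{A universal bound for closed geodesics in non-amenable covers of geometrically finite orbifolds, and return probabilities on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
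We prove that every non-amenable regular cover of a geometrically finite hyperbolic orbifold has $O(e^{\delta T}T^{-5/2})$ closed geodesics of length at most $T$ modulo the covering group, and that its orbital counting function is $O(e^{\delta T}T^{-3/2})$. Here $\delta$ is the critical exponent of the cover. The same lemma shows that every symmetric random walk on a non-amenable group has return probabilities $O(\rho^{n}n^{-3/2})$, and settles the conjecture that this bound holds on all transient transitive graphs. We also prove that the closed geodesics of an arbitrary regular cover lose no mass to the cusps.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the closed geodesics of regular covers of geometrically finite hyperbolic orbifolds. We ask how many of them there are, and whether they run off to the cusps, when nothing is known about the structure of the covering group.

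In \cite{Mor}, Mor used entropy estimates in the cusps to prove that the closed geodesics of an amenable regular cover equidistribute. For the other covers he proved two weaker facts. The exponential growth rate of the number of closed geodesics is at least the critical exponent of the cover, and part of their mass stays in a compact set if this exponent is large enough. Finer counting results have relied on special features of the covering group, such as Fourier analysis when it is abelian.

Our first result is a polynomial correction which is valid for all non-amenable covering groups. Let $G=\SO^{+}(1,\dd)$, let $\Gamma_0<G$ be geometrically finite, and let $\Gamma\triangleleft\Gamma_0$ be non-elementary, with critical exponent $\delta=\delta(\Gamma)$ and covering group $Q=\Gamma_0/\Gamma$. Let $\Per_{\Gamma}(T)$ be the set of periodic orbits of length at most $T$ of the geodesic flow on $\Gamma\backslash T^{1}\HH$. As in \cite{Mor}, $N_T$ is the number of $Q$-orbits in $\Per_\Gamma(T)$. Fix $o\in\HH$.

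\begin{theorem}\label{thm:count}
Assume that $Q$ is not amenable. Then, for $T\geq1$,
\[
\#\{\gamma\in\Gamma:\ d(o,\gamma o)\leq T\}\ll \frac{e^{\delta T}}{T^{3/2}}
\qquad\text{and}\qquad
N_T\ll\frac{e^{\delta T}}{T^{5/2}}.
\]
\end{theorem}

For a $\mathbb{Z}^{k}$-cover of a closed hyperbolic manifold, the two quantities are of order $e^{\delta T}T^{-k/2}$ and $e^{\delta T}T^{-1-k/2}$ \cite{PoSh,PhSa}. So after the exponential term is removed, every non-amenable covering group behaves as if it had dimension at least three.

The lemma behind Theorem~\ref{thm:count} involves no hyperbolic geometry, and it applies equally to random walks.

\begin{theorem}\label{thm:walk}
Let $P$ be an irreducible symmetric Markov kernel on a countable set $V$, invariant under a transitive group of permutations of $V$. Assume that its norm $\rho$ on $\ell^{2}(V)$ is smaller than $1$. Then there is a constant $C$ such that
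\[
P^{n}(x,y)\leq C\rho^{n}n^{-3/2}
\]
for all $x,y\in V$ and $n\geq1$.
\end{theorem}

By Kesten's theorem \cite{Kes}, this covers every symmetric probability measure whose support generates a countable non-amenable group. No moment condition is needed. The following consequence is a folklore conjecture, recorded by Tang in \cite{Tang}.

\begin{corollary}\label{cor:graph}
The simple random walk on a connected, locally finite, transient, vertex-transitive graph of spectral radius $\rho$ returns to its starting point at time $n$ with probability $O(\rho^{n}n^{-3/2})$.
\end{corollary}

The above results are related to earlier work as follows. The asymptotics $c\rho^{n}n^{-3/2}$ hold for finitely supported symmetric aperiodic walks on non-elementary hyperbolic groups \cite{Lal,GL,Gou}, so the exponent in Theorem~\ref{thm:walk} is optimal. They also hold for spectrally non-degenerate walks on relatively hyperbolic groups \cite{Dus}, and there is an analogue for the heat kernel of the universal cover of a closed negatively curved manifold \cite{LL}. Tang \cite{Tang} proved Corollary~\ref{cor:graph} for graphs with a closed, transitive, amenable and non-unimodular group of automorphisms. For a general non-amenable group, the best result known to us is Guivarc'h's theorem that $\sum_n\rho^{-n}P^{n}(x,x)<\infty$ (\cite{Gui}, \cite[\S7]{Woe}), which gives $o(\rho^{n}/n)$. For a general non-amenable cover, the corresponding fact is that the Poincar\'e series of $\Gamma$ converges at $\delta$ \cite{MY,CDST}.

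Gouëzel and Lalley \cite{GL} obtain the exponent $3/2$ from a differential relation: the second derivative of the Green function $f$ is comparable to the cube of the first. Their proof uses Ancona's inequalities, and rests on the fact that a triangle in a hyperbolic group has essentially one center. We follow their plan, and show that one half of the relation needs no geometry. The center of a triangle $a,b,c$ is replaced by the points $z$ at which the ratio $f(z,b)/f(z,c)$ changes. Non-amenability implies that such points are typical. On the other hand $\sqrt{f(z,b)f(z,c)}$ is strictly superharmonic at such points, and this bounds their total weight. The use of geometric means of supersolutions is familiar from Hardy inequalities \cite{DFP}. For covers, superharmonicity is replaced by the monotonicity of the Hellinger affinity under refinement of partitions.

The estimates in the cusps which we need for Theorem~\ref{thm:count} also answer the question of escape of mass. Project each of the $N_T$ classes of periodic orbits to $\Gamma_0\backslash T^{1}\HH$, and let $\nu_T$ be the average of the normalized length measures on the projections. Let $r_{\max}$ be the maximal rank of a cusp of $\Gamma_0$, or $0$ if there is none.

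\begin{theorem}\label{thm:mass}
Let $\Gamma$ be any non-elementary normal subgroup of $\Gamma_0$. Then $\delta(\Gamma)>r_{\max}/2$. Moreover, for every $\epsilon>0$ there is a compact set $\mathcal{X}\subset\Gamma_0\backslash T^{1}\HH$ such that $\nu_T(\mathcal{X})\geq1-\epsilon$ for all large $T$.
\end{theorem}

In \cite[Theorem 1.8]{Mor} the inequality $\delta(\Gamma)>r_{\max}/2$ is a hypothesis, and the conclusion is that a positive proportion of the mass remains. Finally, we show that the bound on the orbital function cannot be improved in any dimension.

\begin{proposition}\label{prop:sharp}
Let $\Gamma_0<G$ be convex cocompact and free on $x_1,\dots,x_k$, where $k\geq3$, and let $\Gamma$ be the normal closure of $x_3,\dots,x_k$. Then $\#\{\gamma\in\Gamma:d(o,\gamma o)\leq T\}$ is not $o(e^{\delta T}T^{-3/2})$.
\end{proposition}

\begin{remark}
A matching lower bound fails in general for random walks \cite{Car}, and we do not claim one for general covers. Nor do we identify the limits of $\nu_T$ when $Q$ is not amenable. A reader who is interested only in random walks needs just \S\ref{sub:main} and \S\ref{sec:walk}.
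\end{remark}

\section{Preliminaries}

We collect here the standard facts that will be used. For geometrically finite groups we refer to \cite{Bow}.

\subsection{Hyperbolic geometry}
For $\beta,\gamma\in\Gamma_0$ and an integer $n\geq0$ put
\[
|\gamma|=d(o,\gamma o),\qquad A_n=\{\gamma\in\Gamma_0:\ n\leq|\gamma|<n+1\},\qquad E(\beta,\gamma)=|\beta|+|\beta^{-1}\gamma|-|\gamma|.
\]
We call $E(\beta,\gamma)$ the \textbf{excess}. It is at least $\max\{0,|\beta|-|\gamma|\}$. Since triangles are thin, the point of $[o,\gamma o]$ at distance $|\beta|-\frac12E(\beta,\gamma)$ from $o$ lies within $\frac12E(\beta,\gamma)+O(1)$ of $\beta o$.

Unless stated otherwise we use the ball model with $o$ at the origin, and $\|\cdot\|$ is the Euclidean norm. For points $x,y$ let $u=1-\|x\|^2\asymp e^{-d(o,x)}$ and $v=1-\|y\|^2\asymp e^{-d(o,y)}$. Then $e^{d(x,y)}\asymp(\|x-y\|^{2}+uv)/uv$, and hence
\begin{equation}\label{eq:far}
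e^{d(o,x)+d(o,y)-d(x,y)}\ll\|x-y\|^{-2}.
\end{equation}
As $|u-v|\leq2\|x-y\|$, we have $\|x-y\|^2+uv\asymp\|x-y\|^2+u^2$, and so
\begin{equation}\label{eq:excess}
e^{E(\beta,\gamma)}\asymp1+e^{2|\beta|}\|\beta o-\gamma o\|^{2}.
\end{equation}

A \textbf{dyadic grid} is a sequence of partitions of $\mathbb{R}^{\dd}$ into cubes of side $2^{-k}$, $k\in\mathbb{Z}$, each refining the previous one. There are $3^{\dd}$ dyadic grids such that every Euclidean ball is contained in a cube of one of them whose side is comparable to the radius of the ball \cite[Lemma 2.5]{HLP}.

\subsection{The thin-thick decomposition}\label{sub:thin}
Let $\mathcal{C}\subset\HH$ be the convex hull of the limit set of $\Gamma_0$. There is a $\Gamma_0$-invariant family of disjoint open horoballs, one at each parabolic fixed point, such that $\Gamma_0$ acts cocompactly on the complement $\mathcal{K}$ of their union in $\mathcal{C}$. The horoballs form finitely many orbits. Let $H_j$ be representatives, with stabilizers $\Pi_j$. The group $\Pi_j$ acts cocompactly on $\partial H_j\cap\mathcal{C}$. Moving $o$ only affects constants, so we assume $o\in\mathcal{K}$. Fix $R\geq1$ such that every point of $\mathcal{K}$ is within $R$ of $\Gamma_0o$, and every point of $\partial H_j\cap\mathcal{C}$ is within $R$ of $\Pi_jo$.

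In the upper half-space model with $H_j$ centered at $\infty$, the group $\Pi_j$ acts by Euclidean isometries which preserve the height. It has a finite index subgroup isomorphic to $\mathbb{Z}^{r_j}$ which acts cocompactly, by translations, on an affine subspace of dimension $r_j$. Therefore, for any Euclidean ball of radius $t\geq1$, there are $\ll t^{r_j}$ elements $p\in\Pi_j$ with $po$ in this ball. Moreover, for $\Pi_j$ and for each of its finite index subgroups,
\begin{equation}\label{eq:parabolic}
\#\{p:\ |p|\leq T\}\asymp e^{r_jT/2}.
\end{equation}

\subsection{Regular covers and closed geodesics}\label{sub:covers}
Geometrically finite groups are of divergence type \cite{Sul}. Hence a theorem of Roblin (\cite{Rob}, see also \cite[Theorem 1.1]{Jae}) gives
\begin{equation}\label{eq:half}
\delta>\tfrac12\delta(\Gamma_0).
\end{equation}

Let $\pi$ be the representation of $\Gamma_0$ on $\ell^2(Q)$ given by $\pi(\gamma)\psi(q)=\psi(q\gamma)$, and let $\one_e$ be the indicator of the identity of $Q$. Thus $\langle\pi(\gamma)\one_e,\one_e\rangle$ is $1$ for $\gamma\in\Gamma$, and is $0$ otherwise. If $Q$ is not amenable, there are finitely supported probability measures $\theta$ on $\Gamma_0$ for which $\|\sum_w\theta(w)\pi(w)\|$ is as small as we wish \cite{Kes}.

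A $Q$-orbit of periodic orbits will be called a \textbf{class}. It is the same as a $\Gamma_0$-orbit of oriented geodesic lines that are translated along themselves by an element of $\Gamma$. Its length $\ell$ is the least positive translation by an element of $\Gamma$. This is an integer multiple of the least positive translation $\ell_0$ by an element of $\Gamma_0$. Such a line lies in $\mathcal{C}$, and it meets $\mathcal{K}$ because no line is contained in a horoball. So for each class we may fix a unit speed representative $c:\mathbb{R}\to\mathcal{C}$ and an element $\gamma_c\in\Gamma$ with
\[
c(0)\in\mathcal{K},\qquad d(c(0),o)\leq R,\qquad \gamma_c\,c(t)=c(t+\ell).
\]
The $\Gamma_0$-conjugacy class of $\gamma_c$ determines the class. By \cite[Remark 6.2]{Mor}, which is based on \cite[Theorem 4.7]{PPS},
\begin{equation}\label{eq:lower}
\liminf_{T\to\infty}\tfrac1T\log N_T\geq\delta.
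\end{equation}

\subsection{Notations}
The parameter $s$ always lies in $(\delta,\delta+1]$. Implicit constants may depend on $\Gamma_0$, $\Gamma$, $o$ and on choices that are fixed once and for all, \emph{but never on $s$}. Other dependencies are shown by subscripts. Elements of $Q$ are regarded as subsets of $\Gamma_0$. We put $\phi(\gamma)=e^{-s|\gamma|}$ and
\[
f(q)=\sum_{\gamma\in q}\phi(\gamma),\qquad f(x,y)=f(x^{-1}y),\qquad \PP_k(s)=\sum_{\gamma\in\Gamma}(1+|\gamma|)^{k}\phi(\gamma).
\]
The kernel $f$ on $Q$ is finite, positive, symmetric and left invariant. We allow its arguments to be elements of $\Gamma_0$. By the triangle inequality,
\begin{equation}\label{eq:harnack}
e^{-s|w|}f(x,y)\leq f(xw,y)\leq e^{s|w|}f(x,y)\qquad(w\in\Gamma_0).
\end{equation}

\section{Main Lemma and Proof of Theorem \ref{thm:count}}

\subsection{The Main Lemma}\label{sub:main}
In this subsection $V$ is any countable set, $a\in V$ is a base point, and $f:V\times V\to(0,\infty)$ is any symmetric kernel. Define
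\[
I_1=f(a,a),\qquad I_2=\sum_{b}f(a,b)^{2},\qquad I_3=\sum_{b,c}f(a,b)f(b,c)f(c,a).
\]

\begin{lemma}[Main Lemma]\label{lem:main}
Assume $I_2<\infty$. Suppose that a function $D:V^{3}\to[0,\infty)$ and positive constants $C_1,C_2,C_3$ satisfy:
\begin{enumerate}
\item\label{c1} $f(x,z)f(z,y)\leq C_1I_1f(x,y)$ for all $x,y,z$;
\item\label{c2} $\sum_{z}f(a,z)\sqrt{f(z,b)f(z,c)}\,D(z,b,c)\leq C_2\sqrt{f(a,b)f(a,c)}$ for all $b,c$;
\item\label{c3} $\sum_{b,c}f(z,b)^{2}f(z,c)^{2}D(z,b,c)\geq I_2^{2}/C_3$ for all $z$.
\end{enumerate}
Then $I_2^{3}\leq C_1^{2}C_2C_3\,I_1^{2}I_3$.
\end{lemma}

\begin{proof}
Write $f_x=f(z,x)$. By \eqref{c1},
\[
f_a(f_bf_c)^{3/2}=(f_af_b)^{1/2}(f_af_c)^{1/2}(f_bf_c)\leq C_1^2I_1^{2}\sqrt{f(a,b)f(a,c)}\,f(b,c).
\]
Multiply this by $f_a\sqrt{f_bf_c}\,D(z,b,c)$ and sum over $z$. By \eqref{c2},
\[
\sum_{z}f_a^{2}f_b^{2}f_c^{2}\,D(z,b,c)\leq C_1^{2}C_2I_1^{2}\,f(a,b)f(b,c)f(c,a).
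\]
Now sum over $b$ and $c$. The right side becomes $C_1^2C_2I_1^2I_3$. By \eqref{c3}, the left side becomes at least $\sum_zf(a,z)^2I_2^2/C_3=I_2^3/C_3$.
\end{proof}

The conclusion will be used through the following elementary fact.

\begin{lemma}\label{lem:ode}
Let $\Phi:(0,t_0]\to(0,\infty)$ be a $C^2$ function with $\Phi'<0$ and $|\Phi'|^{3}\leq C\Phi^{2}\Phi''$. Then $\Phi$ is bounded and $|\Phi'(t)|=O(t^{-1/2})$.
\end{lemma}

\begin{proof}
Put $J=-\Phi'$. Then $(1/J)'=\Phi''/J^{2}\geq J/(C\Phi^{2})=C^{-1}(1/\Phi)'$. Suppose that $\Phi$ is unbounded, so that $1/\Phi(\epsilon)\to0$ as $\epsilon\to0$. Integrating from $\epsilon$ to $t$ and letting $\epsilon\to0$ gives $1/J\geq1/(C\Phi)$. Thus $|(\log\Phi)'|\leq C$, which is a contradiction.

So $\Phi$ is bounded, and $(J^{-2})'=2\Phi''/J^{3}\geq2/(C\sup\Phi^{2})$. Integrating once more gives $J(t)^{-2}\geq2t/(C\sup\Phi^2)$.
\end{proof}

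\subsection{A treatment of the cusps}\label{sub:cusps}
We return to the kernel $f$ on $V=Q$, with $a=e$. In terms of convolution on $\Gamma_0$,
\[
I_k=\sum_{\gamma\in\Gamma}\phi^{*k}(\gamma)\qquad(k=1,2,3).
\]
The aim of this subsection is to compare $I_k$ with $\PP_{k-1}$. We do not assume here that $Q$ is non-amenable.

\begin{lemma}\label{lem:gap}
$\delta>r_{\max}/2$.
\end{lemma}

\begin{proof}
If there are no cusps, this follows from \eqref{eq:half}. Otherwise let $\xi$ be a parabolic fixed point of $\Gamma_0$ of rank $r=r_{\max}$, and let $\Pi\cong\mathbb{Z}^{r}$ have finite index in its stabilizer. Choose $h\in\Gamma$ with $h\xi\neq\xi$, and a closed neighborhood $U$ of $\xi$ in the closed ball with $hU\cap U=\emptyset$.

The group $\Pi$ acts properly on the closed ball minus $\xi$. So after passing to a finite index subgroup, $phU\subset U$ for all $p\in\Pi\smallsetminus\{e\}$. The sets $phU$ are pairwise disjoint, because $hU\cap p^{-1}p'hU\subset hU\cap U$ for $p\ne p'$. Consequently, for each $n$, the product $p_1h\cdots p_nh$ determines the elements $p_i\in\Pi\smallsetminus\{e\}$. This product belongs to $\Gamma$ if $p_1\cdots p_n=e$.

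By \eqref{eq:parabolic}, $\sum_{p\in\Pi}e^{-r|p|/2}=\infty$. Hence there are a finite symmetric set $\Sigma\subset\Pi\smallsetminus\{e\}$ and a number $t>r/2$ such that $Z=e^{-t|h|}\sum_{p\in\Sigma}e^{-t|p|}>1$. Let $\theta$ be the probability measure on $\Sigma$ proportional to $e^{-t|p|}$. The support of $\theta^{*n}$ has $\ll n^r$ points, so $\theta^{*2n}(e)=\|\theta^{*n}\|_2^2\gg n^{-r}$. Therefore
\[
\sum_{\gamma\in\Gamma}e^{-t|\gamma|}\geq Z^{2n}\theta^{*2n}(e)\longrightarrow\infty,
\]
and $\delta\geq t$.
\end{proof}

Put $\delta_*=\frac12\max\{\delta(\Gamma_0),r_{\max}\}$. By \eqref{eq:half} and Lemma~\ref{lem:gap} we may fix numbers
\[
\delta_*<\sigma''<\sigma'<\sigma<\delta,\qquad \kappa=\delta-\sigma.
\]
The number $2\delta_*$ is the Assouad dimension of the limit set \cite{Fra}, and the next lemma is a form of this fact.

\begin{lemma}\label{lem:uniform}
For all $\gamma\in\Gamma_0$ and $n\geq0$ we have $\sum_{\beta\in A_n}e^{-\sigma E(\beta,\gamma)}\ll1$.
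\end{lemma}

\begin{proof}
We first show that, uniformly in $y\in\mathcal{C}$,
\begin{equation}\label{eq:uniform}
\#\{\beta\in\Gamma_0:\ d(y,\beta o)\leq T\}\ll e^{2\sigma'T}.
\end{equation}
As $2\sigma''>\delta(\Gamma_0)$, we have $\#\{\beta:|\beta|\leq T\}\ll e^{2\sigma''T}$. This settles the case $y\in\mathcal{K}$.

In the other case we may assume $y\in H_j$. The segment $[y,\beta o]$ meets $\partial H_j\cap\mathcal{C}$, so there is $p\in\Pi_j$ with
\[
d(y,po)+|p^{-1}\beta|\leq d(y,\beta o)+2R.
\]
Use the upper half-space model with $H_j$ centered at $\infty$ and $o$ at height $1$. If $d(y,po)\leq u$, then the height $y_{\dd}$ of $y$ is at most $e^{u}$, and $\|y-po\|^{2}\leq2y_{\dd}\cosh u\leq2e^{2u}$. By \S\ref{sub:thin} there are $\ll e^{r_ju}\leq e^{2\sigma''u}$ such elements $p$. Summing $e^{2\sigma''u}e^{2\sigma''(T-u)}$ over the integers $0\le u\leq T+2R+1$ proves \eqref{eq:uniform}.

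Now let $k\geq1$, and let $y$ be the point of $[o,\gamma o]$ whose distance from $o$ is closest to $n-k/2$. Suppose that $\beta\in A_n$ has excess $E=E(\beta,\gamma)\leq k$. The point of $[o,\gamma o]$ at distance $|\beta|-E/2$ from $o$ is within $1+(k-E)/2$ of $y$, and within $E/2+O(1)$ of $\beta o$. So $d(y,\beta o)\leq k/2+O(1)$. By \eqref{eq:uniform} there are $\ll e^{\sigma'k}$ such $\beta$. The lemma follows, since $\sigma'<\sigma$.
\end{proof}

The operators in the next statement are the pieces of the twisted Poincar\'e series of \cite{CDST}.

\begin{corollary}\label{cor:schur}
The self-adjoint operators $X_n=e^{-\delta n}\sum_{\beta\in A_n}\pi(\beta)$ satisfy $\|X_n\|\ll1$. Moreover $I_2\ll\PP_1(s)<\infty$ and $I_3\ll\PP_2(s)$.
\end{corollary}

\begin{proof}
We have $\phi(\gamma\beta)=\phi(\gamma)e^{s|\beta|}e^{-sE(\beta,\gamma^{-1})}$. By Lemma~\ref{lem:uniform}, it follows that $\sum_{\beta\in A_n}f(q\beta)\ll e^{sn}f(q)$ for all $q\in Q$. Schur's test with the positive function $f$ gives $\|X_n\|\ll e^{(s-\delta)n}$, and we let $s\to\delta$.

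Next, for $k=0,1$, Lemma~\ref{lem:uniform} and the inequality $E(\beta,\gamma)\geq|\beta|-|\gamma|$ give
\[
\sum_{\beta\in\Gamma_0}(1+|\beta|)^{k}e^{-sE(\beta,\gamma)}\ll\sum_{n\geq0}(1+n)^{k}e^{-\kappa\max\{0,n-|\gamma|\}}\ll(1+|\gamma|)^{k+1}.
\]
Since $\phi(\beta)\phi(\beta^{-1}\gamma)=\phi(\gamma)e^{-sE(\beta,\gamma)}$, the case $k=0$ gives $\phi^{*2}(\gamma)\ll(1+|\gamma|)\phi(\gamma)$. The case $k=1$ then gives $\phi^{*3}(\gamma)\ll(1+|\gamma|)^2\phi(\gamma)$.
\end{proof}

For a bound in the other direction we cut geodesics at their visits to $\mathcal{K}$. A \textbf{segment for} $\gamma\in\Gamma_0$ is a unit speed geodesic $c:[0,\ell]\to\mathcal{C}$ with endpoints in $\mathcal{K}$, such that $d(c(0),o)\leq R$ and $d(c(\ell),\gamma o)\leq R$. One example is $[o,\gamma o]$. Another is $c|_{[0,\ell]}$ for $\gamma=\gamma_c$, in the notation of \S\ref{sub:covers}.

Given $L\geq1$, put $t_0=0$. Having defined $t_{i-1}$, let $v_i=\min\{t_{i-1}+L,\ell\}$. Let $u_i$ be the last time $\leq v_i$, and $t_i$ the first time $\geq v_i$, at which $c$ is in $\mathcal{K}$. Stop at the first $m\geq1$ with $t_m=\ell$. The times $t_0,\dots,t_{m-1}$ are $L$-separated, so $\ell\geq(m-1)L$.

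Choose $\gamma_i,\gamma_i'\in\Gamma_0$ with $\gamma_io$ within $R$ of $c(t_i)$ and $\gamma_i'o$ within $R$ of $c(u_i)$. We take $\gamma_0=e$, $\gamma_m=\gamma$, and $\gamma_i'=\gamma_i$ if $u_i=t_i$. Setting $g_i=\gamma_{i-1}^{-1}\gamma_i'$ and $p_i=(\gamma_i')^{-1}\gamma_i$, we get
\[
\gamma=g_1p_1\cdots g_mp_m,\qquad|g_i|\leq u_i-t_{i-1}+2R\leq L+2R,\qquad|p_i|\leq t_i-u_i+2R.
\]
If $u_i<t_i$, then $c$ stays in one horoball between these two times. Hence $p_i$ always belongs to the set
\[
\mathcal{E}=\{e\}\cup\bigcup\nolimits_j\{gpg':\ p\in\Pi_j,\ |g|,|g'|\leq2R\},
\]
and $\sum_{p\in\mathcal{E}}e^{-\sigma'|p|}<\infty$ by \eqref{eq:parabolic}. Write $\Theta=\sum_i(t_i-u_i)$. For $s_1,s_2\in[0,\delta]$ we have
\begin{equation}\label{eq:weights}
e^{-s_1(\ell-\Theta)-s_2\Theta}\leq e^{4R\delta m}\prod_{i=1}^{m}e^{-s_1|g_i|-s_2|p_i|}.
\end{equation}

Until \S\ref{sec:mass} we take $L=1$. We call a segment \textbf{sparse} if $m\leq\vartheta\ell$, where $\vartheta$ is the constant of the next lemma.

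\begin{lemma}\label{lem:sparse}
There is $\vartheta>0$ such that the set $\mathcal{B}$ of all $\gamma\in\Gamma_0$ that have a sparse segment satisfies $\sum_{\gamma\in\mathcal{B}}e^{-\sigma|\gamma|}<\infty$. Furthermore, $\PP_1(s)\ll I_2$.
\end{lemma}

\begin{proof}
For a sparse segment, $e^{-\sigma|\gamma|}\ll e^{-\sigma\ell}\leq e^{-(\sigma-\sigma')m/\vartheta}e^{-\sigma'\ell}$. Apply \eqref{eq:weights} with $s_1=s_2=\sigma'$, and sum over all $m$ and all possible $g_i,p_i$. We get
\[
\sum_{\gamma\in\mathcal{B}}e^{-\sigma|\gamma|}\ll\sum_{m\geq1}\big(Ce^{-(\sigma-\sigma')/\vartheta}\big)^{m}
\]
with $C$ independent of $\vartheta$. This is finite for small $\vartheta$.

In particular $\mathcal{B}$ contributes $\ll1\leq I_2$ to $\PP_1(s)$. If $\gamma\notin\mathcal{B}$, the segment $[o,\gamma o]$ has $m\gg1+|\gamma|$. No element occurs more than $2R+1$ times among $\gamma_0,\dots,\gamma_{m-1}$, and $E(\gamma_i,\gamma)\leq2R$. So $\phi^{*2}(\gamma)\gg(1+|\gamma|)\phi(\gamma)$. Summing over $\gamma\in\Gamma\smallsetminus\mathcal{B}$ finishes the proof.
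\end{proof}

\subsection{Shadows}
We now verify the three hypotheses of the Main Lemma. For $b\in Q$, let $\mu_b$ be the measure on $\mathbb{R}^{\dd}$ obtained by placing mass $\phi(\beta)$ at $\beta o$ for each $\beta\in b$. Its total mass is $f(e,b)$. Let $B_\zeta(K)$ be the Euclidean ball with center $\zeta o$ and radius $Ke^{-|\zeta|}$. The following is a version of Roblin's shadow principle \cite{Rob}.

\begin{lemma}\label{lem:shadow}
There is $K\geq1$ such that for all $K'\geq K$, $\zeta\in\Gamma_0$ and $b\in Q$,
\[
\mu_b(B_\zeta(K'))\asymp_{K'}\phi(\zeta)f(\zeta,b).
\]
\end{lemma}

\begin{proof}
We have $\phi(\beta)=\phi(\zeta)\phi(\zeta^{-1}\beta)e^{sE(\zeta,\beta)}$. By \eqref{eq:excess}, $E(\zeta,\beta)\ll_{K'}1$ if $\beta o\in B_\zeta(K')$. This gives the upper bound.

As $\Gamma$ fixes no point of the closed ball, for any two points $x,y$ of the closed ball there is $h\in\Gamma$ with $hx\neq y$. By compactness, there are a finite set $F\subset\Gamma$ and $\eta>0$ such that one can always find $h\in F$ with $\|hx-y\|\geq\eta$. Given $\beta\in b$, choose such an $h$ for $x=\zeta^{-1}\beta o$ and $y=\zeta^{-1}o$, and put $\beta'=\zeta h\zeta^{-1}\beta$. Since $\Gamma$ is normal, $\beta'\in b$.

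By \eqref{eq:far}, applied to $hx$ and $y$, we have $E(\zeta,\beta')\ll1$. So by \eqref{eq:excess}, $\beta'o\in B_\zeta(K)$ for a constant $K$. Moreover
\[
\phi(\beta')\geq\phi(\zeta)\phi(h\zeta^{-1}\beta)\gg\phi(\zeta)\phi(\zeta^{-1}\beta),
\]
and the map $\beta\mapsto\beta'$ is at most $|F|$-to-one. Summing over $\beta\in b$ gives the lower bound.
\end{proof}

\begin{lemma}\label{lem:c1}
$f(x,z)f(z,y)\ll I_1f(x,y)$ for all $x,y,z\in Q$.
\end{lemma}

\begin{proof}
We may assume $x=e$. By Vitali's covering lemma there are elements $\zeta_i\in z$ such that the balls $B_{\zeta_i}(K)$ are disjoint and the balls $B_{\zeta_i}(5K)$ cover all the atoms of $\mu_z$. By Lemma~\ref{lem:shadow},
\begin{align*}
f(e,z)&\leq\sum_i\mu_z(B_{\zeta_i}(5K))\ll I_1\sum_i\phi(\zeta_i),\\
f(z,y)\sum_i\phi(\zeta_i)&\ll\sum_i\mu_y(B_{\zeta_i}(K))\leq f(e,y).\qedhere
\end{align*}
\end{proof}

By Lemma~\ref{lem:shadow} there is a constant $C_0$ such that, for all $\zeta$ and $b$, and every Borel set $U$ with $B_\zeta(K)\subset U\subset B_\zeta(2K)$,
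\begin{equation}\label{eq:C0}
C_0^{-1}\leq\frac{\mu_b(U)}{\phi(\zeta)f(\zeta,b)}\leq C_0.
\end{equation}
Put $M=4C_0^{4}$. For $w\in\Gamma_0$ define
\[
D_w(z,b,c)=\begin{cases}1&\text{if }\ \dfrac{f(zw,b)}{f(zw,c)}\geq M\,\dfrac{f(z,b)}{f(z,c)},\\[2mm]0&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:c2}
For all $w\in\Gamma_0$ and $b,c\in Q$,
\[
\sum_{z\in Q}f(e,z)\sqrt{f(z,b)f(z,c)}\,D_w(z,b,c)\ll_w\sqrt{f(e,b)f(e,c)}.
\]
\end{lemma}

\begin{proof}
For a cube $I$ let $H(I)=\sqrt{\mu_b(I)\mu_c(I)}$. For $I$ in a dyadic grid and $n\geq1$, let $\Delta_n(I)=H(I)-\sum_JH(J)$, where $J$ runs over the descendants of $I$ of generation $n$. By the Cauchy--Schwarz inequality, $\Delta_n(I)\geq0$. For the same reason, the sum $h_k$ of $H(I)$ over the cubes of side $2^{-k}$ is non-increasing in $k$ and is at most $\sqrt{f(e,b)f(e,c)}$. Hence, in each grid,
\begin{equation}\label{eq:telescope}
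\sum_I\Delta_n(I)=\sum_{k\in\mathbb{Z}}(h_k-h_{k+n})\leq n\sqrt{f(e,b)f(e,c)}.
\end{equation}

Let $\zeta\in\Gamma_0$. Since $E(\zeta,\zeta w)\leq2|w|$, it follows from \eqref{eq:excess} that $B_\zeta(K)\cup B_{\zeta w}(K)$ has diameter $\asymp_we^{-|\zeta|}$. Choose a cube $I_\zeta$ of side $\asymp_we^{-|\zeta|}$ which contains this set and belongs to one of our $3^{\dd}$ grids. If $I_\zeta=I_{\zeta'}$, then $|\zeta|-|\zeta'|=O_w(1)$, and $E(\zeta,\zeta')\ll_w1$ by \eqref{eq:excess}. So $|\zeta^{-1}\zeta'|\ll_w1$. Thus each cube is chosen $\ll_w1$ times.

Fix $n$, depending only on $w$, such that the descendants of $I_\zeta$ of generation $n$ have diameter less than $Ke^{-|\zeta|-|w|}$. Let $U$ be the union of those that meet $B_\zeta(K)$, and $U'$ the union of those that meet $B_{\zeta w}(K)$. Then \eqref{eq:C0} applies to $(U,\zeta)$ and to $(U',\zeta w)$. Let $p$ and $q$ be the restrictions of $\mu_b$ and $\mu_c$ to $I_\zeta$, normalized to be probability measures. By Lemma~\ref{lem:shadow} and \eqref{eq:harnack}, $p(U')\gg_w1$ and $q(U)\gg_w1$.

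Suppose now that $D_w(\zeta,b,c)=1$. By \eqref{eq:C0} and the choice of $M$,
\[
\frac{p(U')}{q(U')}\geq4\,\frac{p(U)}{q(U)}.
\]
So either $p(U')\geq2q(U')$ or $q(U)\geq2p(U)$. In both cases $\sum_J|p(J)-q(J)|\gg_w1$. By the Cauchy--Schwarz inequality,
\[
\frac{\Delta_n(I_\zeta)}{H(I_\zeta)}=\frac12\sum_J\Big(\sqrt{p(J)}-\sqrt{q(J)}\Big)^{2}\geq\frac18\Big(\sum_J|p(J)-q(J)|\Big)^{2}\gg_w1.
\]
Using Lemma~\ref{lem:shadow} again, we conclude that for every $\zeta\in\Gamma_0$,
\[
\phi(\zeta)\sqrt{f(\zeta,b)f(\zeta,c)}\,D_w(\zeta,b,c)\ll_w\Delta_n(I_\zeta).
\]
The sum of the left side over $\zeta\in\Gamma_0$ is the sum in the statement. The sum of the right side is bounded by means of \eqref{eq:telescope}.
\end{proof}

The next lemma is the only place where non-amenability is used.

\begin{lemma}\label{lem:c3}
Assume that $Q$ is not amenable. There is a finite set $W\subset\Gamma_0$ such that for every $s$ some $w\in W$ satisfies
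\[
\sum_{b,c}f(z,b)^{2}f(z,c)^{2}D_w(z,b,c)\gg I_2^{2}\qquad\text{for all }z\in Q.
\]
\end{lemma}

\begin{proof}
By invariance we may take $z=e$. Let $W$ be the support of a finitely supported probability measure $\theta$ with $\|\sum_w\theta(w)\pi(w)\|\leq1/(4M)$. Then some $w\in W$ satisfies $\langle\pi(w)f,f\rangle\leq I_2/(4M)$.

Choose $b\in Q$ at random with probability $f(e,b)^2/I_2$, and put $Y(b)=f(w,b)/f(e,b)$. Then
\[
\mathbb{E}Y=\frac{\langle\pi(w)f,f\rangle}{I_2}\leq\frac1{4M},\qquad\mathbb{E}Y^{2}=1,\qquad 0<Y\leq e^{s|w|}.
\]
Hence $Y\leq1/(2M)$ with probability at least $\frac12$, and $Y\geq\frac12$ with probability at least $\frac34e^{-2s|w|}$. If $Y(b)\geq\frac12$ and $Y(c)\leq1/(2M)$, then $D_w(e,b,c)=1$. So the sum in the statement is at least $\frac38e^{-2s|w|}I_2^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}
By Lemmas \ref{lem:c1}, \ref{lem:c2} and \ref{lem:c3}, the Main Lemma applies with constants independent of $s$. So $I_2^3\ll I_1^2I_3$. We have $I_1=\PP_0$, and by Corollary~\ref{cor:schur} and Lemma~\ref{lem:sparse} we get $\PP_1^{3}\ll\PP_0^{2}\PP_2$. The function
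\[
\Phi(t)=\sum_{\gamma\in\Gamma}e^{-(\delta+t)(1+|\gamma|)},\qquad0<t\leq1,
\]
satisfies $(-1)^k\Phi^{(k)}(t)\asymp\PP_k(\delta+t)$ for $k=0,1,2$. Hence Lemma~\ref{lem:ode} gives $\PP_1(s)\ll(s-\delta)^{-1/2}$. Put $y_n=e^{-\delta n}\#(\Gamma\cap A_n)$. Taking $s=\delta+1/N$, we obtain
\begin{equation}\label{eq:average}
\sum_{n\leq N}(n+1)y_n\ll N^{1/2}\qquad(N\geq1).
\end{equation}

We turn this into a bound on each $y_n$. Let
\[
x_n=\|X_n\one_e\|^{2}=e^{-2\delta n}\,\#\{(\alpha,\beta)\in A_n\times A_n:\ \alpha\beta\in\Gamma\}.
\]
If $\alpha,\beta\in A_n$ and $\gamma=\alpha\beta\in A_k$, then $k\leq2n+1$ and $E(\alpha,\gamma)\leq2n+2-k$. By Lemma~\ref{lem:uniform}, each such $\gamma$ arises from $\ll e^{\sigma(2n-k)}$ pairs. Thus $x_n\ll\sum_{k\leq2n+1}e^{-\kappa(2n-k)}y_k$, and so \eqref{eq:average} holds with $x_n$ in place of $y_n$. By the Cauchy--Schwarz inequality, the sum of $\sqrt{x_n}$ over $2^{j}\leq n+1<2^{j+1}$ is $\ll2^{j/4}$. Therefore
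\begin{equation}\label{eq:roots}
\sum_{n\leq N}\sqrt{x_n}\ll N^{1/4}.
\end{equation}

Let $n\geq1$ and $\gamma\in(\Gamma\cap A_n)\smallsetminus\mathcal{B}$. The segment $[o,\gamma o]$ has $m\gg n$. So the indices $0\leq i\leq j<m$ give $\gg n^{2}$ distinct factorizations
\[
\gamma=\gamma_i\cdot(\gamma_i^{-1}\gamma_j)\cdot(\gamma_j^{-1}\gamma).
\]
The three factors lie in sets $A_{k_1},A_{k_2},A_{k_3}$ with $k_1+k_2+k_3=n+O(1)$. By Corollary~\ref{cor:schur}, the number of triples in $A_{k_1}\times A_{k_2}\times A_{k_3}$ whose product lies in $\Gamma$ is
\[
e^{\delta(k_1+k_2+k_3)}\langle X_{k_2}X_{k_3}\one_e,X_{k_1}\one_e\rangle\ll e^{\delta n}\sqrt{x_{k_1}x_{k_3}}.
\]
Given $k_1$ and $k_3$, there are $O(1)$ choices for $k_2$. So \eqref{eq:roots} gives
\[
n^{2}\cdot\#\big((\Gamma\cap A_n)\smallsetminus\mathcal{B}\big)\ll e^{\delta n}n^{1/2}.
\]
As $\#(\mathcal{B}\cap A_n)\ll e^{\sigma n}$, we conclude that $y_n\ll n^{-3/2}$. Summing $e^{\delta n}y_n$ over $n\leq T$ proves the first assertion.

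For the second assertion we may assume that $T$ is large. A class with $\ell_0\leq T/2$ is determined by an element $\gamma\in\Gamma_0$ with $|\gamma|\leq T/2+2R$, so there are $\ll e^{\sigma T}$ such classes. There are also $\ll e^{\sigma T}$ classes with $\ell\leq T$ and $\gamma_c\in\mathcal{B}$. Every other class of length at most $T$ has $\ell=\ell_0>T/2$, and its segment $c|_{[0,\ell]}$ has $m\gg T$.

For such a class consider the elements $\gamma_i^{-1}\gamma_c\gamma_i$, $0\leq i<m$. They belong to $\Gamma$, and they move $o$ by at most $T+2R$. If two of them coincide, then $\gamma_j\gamma_i^{-1}$ commutes with $\gamma_c$, and so it translates $c$ along itself by a multiple of $\ell$. It follows that $t_j-t_i$ is within $2R$ of $\{-\ell,0,\ell\}$. For a given $i$ this leaves $O(1)$ values of $j$. So each of these classes yields $\gg T$ distinct elements of $\Gamma$, and different classes yield different elements. By the first assertion,
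\[
N_T\ll e^{\sigma T}+T^{-1}\,\#\{\gamma\in\Gamma:\ |\gamma|\leq T+2R\}\ll e^{\delta T}T^{-5/2}.
\]
This completes the proof. \qed

\section{Proofs of Theorem \ref{thm:walk} and Corollary \ref{cor:graph}}\label{sec:walk}

In this section implicit constants depend only on $P$.

\begin{proof}[Proof of Theorem \ref{thm:walk}]
Fix $a\in V$. For $\lambda\in(\rho,1]$ we apply the Main Lemma to the Green function
\[
f=(\lambda-P)^{-1}=\sum_{k\geq0}\lambda^{-k-1}P^{k}.
\]
It is symmetric and strictly positive, and its rows are in $\ell^2(V)$. By transitivity, $f(z,z)=I_1$ and $\sum_bf(z,b)^2=I_2$ for all $z$. Also $Pf(\cdot,b)\leq\lambda f(\cdot,b)$ for all $b$. Define
\[
Y_{z,z'}(b)=\frac{f(z',b)}{f(z,b)},\qquad D(z,b,c)=\frac12\sum_{z'}P(z,z')\Big(\sqrt{Y_{z,z'}(b)}-\sqrt{Y_{z,z'}(c)}\Big)^{2}.
\]

\emph{Hypothesis \eqref{c1}.} Let $F(x,z)$ be the sum over $k\geq0$ of $\lambda^{-k}$ times the probability that the walk from $x$ first visits $z$ at time $k$. Splitting paths at this visit gives $f(x,z)=F(x,z)I_1$ and $f(x,y)\geq F(x,z)f(z,y)$. So we may take $C_1=1$.

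\emph{Hypothesis \eqref{c2}.} Let $g=f(\cdot,b)$ and $h=f(\cdot,c)$. Expanding the square,
\[
\sqrt{gh}\,D(\cdot,b,c)=\frac{\sqrt{gh}}2\Big(\frac{Pg}{g}+\frac{Ph}{h}\Big)-P\sqrt{gh}\leq(\lambda-P)\sqrt{gh}.
\]
The function $\sqrt{gh}$ is in $\ell^2(V)$. Applying the positive kernel $f=(\lambda-P)^{-1}$ and evaluating at $a$ gives \eqref{c2} with $C_2=1$.

\emph{Hypothesis \eqref{c3}.} Choose $\tau>0$ such that the set $S(z)=\{z':P(z,z')\geq\tau\}$ satisfies $\sum_{z'\in S(z)}P(z,z')\geq(1+\rho)/2$. By transitivity, the same $\tau$ works for all $z$. Fix $z$ and choose $b$ at random with probability $f(z,b)^2/I_2$. Then $\mathbb{E}Y_{z,z'}^2=1$, so $\Xi(z')=\mathbb{E}Y_{z,z'}$ lies in $(0,1]$. As $P$ commutes with $f$,
\[
\sum_{z'}P(z,z')\,\Xi(z')=\frac{\langle Pf(z,\cdot),f(z,\cdot)\rangle}{I_2}\leq\rho.
\]
For $z'\in S(z)$ we have $Y_{z,z'}\leq\lambda/\tau\leq1/\tau$. Since $(y-y')^2\leq\frac4\tau(\sqrt y-\sqrt{y'})^2$ for $y,y'\in[0,1/\tau]$, it follows that
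\[
\Var\sqrt{Y_{z,z'}}\geq\frac\tau4\Var Y_{z,z'}=\frac\tau4\big(1-\Xi(z')^2\big)\geq\frac\tau4\big(1-\Xi(z')\big).
\]
Therefore
\[
\frac1{I_2^2}\sum_{b,c}f(z,b)^2f(z,c)^2D(z,b,c)=\sum_{z'}P(z,z')\Var\sqrt{Y_{z,z'}}\geq\frac\tau4\Big(\frac{1+\rho}2-\rho\Big).
\]

The Main Lemma now gives
\[
I_2^{3}\leq\frac{8}{\tau(1-\rho)}\,I_1^{2}I_3.
\]
Here $I_k=(\lambda-P)^{-k}(a,a)$. Regarded as a function $\Phi$ of $t=\lambda-\rho$, the quantity $I_1$ satisfies $\Phi'=-I_2$ and $\Phi''=2I_3$. By Lemma~\ref{lem:ode},
\[
I_2=\sum_{k\geq0}(k+1)\lambda^{-k-2}P^{k}(a,a)\ll(\lambda-\rho)^{-1/2}.
\]

The sequence $v_j=\rho^{-2j}P^{2j}(a,a)=\|(P/\rho)^j\one_a\|^2$ is non-increasing. For large $j$ take $\lambda=\rho(1+1/j)$, and keep only the terms with even $k\leq2j$. We get $j^{2}v_j\ll j^{1/2}$, that is, $v_j\ll j^{-3/2}$. Finally, with $j=\lfloor n/2\rfloor$,
\[
P^{n}(x,y)=\langle P^{n-2j}P^{j}\one_x,P^{j}\one_y\rangle\leq\rho^{n}v_j\ll\rho^nn^{-3/2}.\qedhere
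\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graph}]
The graph is regular, so the kernel of the simple random walk is symmetric. If $\rho<1$, apply Theorem~\ref{thm:walk}. The case $\rho=1$ is classical. By the theorems of Gromov, Trofimov and Varopoulos, a transient transitive graph has at least cubic volume growth, and its return probabilities are then $O(n^{-3/2})$; see \cite[\S5 and \S14]{Woe}.
\end{proof}

\section{Proof of Theorem \ref{thm:mass}}\label{sec:mass}

The first assertion is Lemma~\ref{lem:gap}. For the second, let $\epsilon\in(0,1)$ and $\eta=\kappa\epsilon/2$. Cut the segment $c|_{[0,\ell]}$ of each class as in \S\ref{sub:cusps}, this time with a large $L$. Consider the operators
\[
A=\sum_{|g|\leq L+2R}e^{-\delta|g|}\pi(g),\qquad B=\sum_{p\in\mathcal{E}}e^{-\sigma|p|}\pi(p).
\]
By Corollary~\ref{cor:schur} we have $\|A\|\ll L$, and clearly $\|B\|\ll1$.

A class is determined by its sequence $(g_1,p_1,\dots,g_m,p_m)$, and the product of this sequence is $\gamma_c\in\Gamma$. Using \eqref{eq:weights} with $(s_1,s_2)=(\delta,\sigma)$, together with $\ell\geq(m-1)L$, we obtain
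\[
\sum_{\text{classes}}e^{-(\delta+\eta)\ell+\kappa\Theta}\leq\sum_{m\geq1}e^{-\eta L(m-1)}e^{4R\delta m}\langle(AB)^{m}\one_e,\one_e\rangle\leq e^{\eta L}\sum_{m\geq1}\big(CLe^{-\eta L}\big)^{m},
\]
where $C$ does not depend on $L$. Fix $L$ for which the last series converges.

A class with $\ell\leq T$ and $\Theta\geq\epsilon\ell$ contributes at least $e^{-(\delta-\eta)T}$ to the left side. So there are $\ll_\epsilon e^{(\delta-\eta)T}$ such classes. By \eqref{eq:lower}, their proportion among the $N_T$ classes tends to $0$.

Let $\mathcal{X}\subset\Gamma_0\backslash T^1\HH$ be the compact set of vectors whose base point is within $L+R$ of $\Gamma_0o$. A class projects into $\mathcal{X}$ during each of the intervals $[t_{i-1},u_i]$. So its normalized length measure gives the complement of $\mathcal{X}$ mass at most $\Theta/\ell$. It follows that $\nu_T(\mathcal{X})\geq1-2\epsilon$ for all large $T$. As $\epsilon$ was arbitrary, the theorem is proved. \qed

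\section{Proof of Proposition \ref{prop:sharp}}

Write $l(\cdot)$ for the word length, both in $\Gamma_0$ and in the group $Q$, which is free on $x_1,x_2$. Clearly $|\gamma|\ll l(\gamma)$. The orbit map of $\Gamma_0$ is a quasi-isometric embedding. So by the Morse lemma,
\begin{equation}\label{eq:morse}
\phi(\alpha\beta)\ll\phi(\alpha)\phi(\beta)\qquad\text{whenever }l(\alpha\beta)=l(\alpha)+l(\beta).
\end{equation}
Let $\Lambda$ be the norm of $\sum_\gamma\phi(\gamma)\pi(\gamma)$. We bound it from both sides.

A reduced word $\gamma$ can be split into $j+1$ consecutive subwords, possibly empty, in at least $l(\gamma)^j/j!$ ways. By \eqref{eq:morse}, there is a constant $C$ such that $|\gamma|^j\phi(\gamma)/j!\leq C^j\phi^{*(j+1)}(\gamma)$ for all $j\geq0$. Hence, for $\epsilon>0$,
\[
\sum_{\gamma\in\Gamma}e^{-(s-\epsilon)|\gamma|}\leq\sum_{j\geq0}(C\epsilon)^{j}\Lambda^{j+1}.
\]
The left side is infinite for $\epsilon=2(s-\delta)$. So $\Lambda\gg(s-\delta)^{-1}$.

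Now let $q=q_1q_2$ be a reduced product in $Q$. The prefixes of any $\gamma\in q$ project to a path from $e$ to $q$ in the Cayley tree of $Q$, and this path visits $q_1$. By \eqref{eq:morse}, $f(q)\ll f(q_1)f(q_2)$. So the numbers $\omega_n=\sum_{l(q)=n}f(q)^2$ satisfy $\omega_{n+j}\leq C'\omega_n\omega_j$ for a constant $C'$. Their sum is $I_2\geq1$. Hence there is $n$ with $1\leq n\ll I_2$ and $C'\omega_n\leq\frac12$, and then $\omega_{kn+j}\leq2^{-k}\omega_j$ for all $k$ and $j$. Haagerup's inequality \cite{Haa} states that $\Lambda\leq\sum_i(i+1)\sqrt{\omega_i}$. Therefore
\[
\Lambda\leq\sum_{k\geq0}(k+1)n\,2^{-k/2}\sum_{j<n}\sqrt{\omega_j}\ll n\sqrt{nI_2}\ll I_2^{2}.
\]

Combining the two bounds with Corollary~\ref{cor:schur}, we get $\PP_1(s)\gg I_2\gg(s-\delta)^{-1/2}$. If the orbital function were $o(e^{\delta T}T^{-3/2})$, then $\PP_1(s)$ would be $o((s-\delta)^{-1/2})$ as $s\to\delta$. This is a contradiction. \qed

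\end{document}
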